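# The invisible drift burst: an exact non-degeneracy criterion for Gaussian multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** A drift that explodes at a known time is certain to show in a Brownian path precisely when its square is not integrable. If the time is unknown, visibility is equivalent to the degeneracy of a Gaussian multiplicative chaos, and deciding when a chaos degenerates is a problem that goes back to Kahane (1985). We solve it for every reference measure on $\mathbb R^d$ and every covariance that is, up to bounded errors, a decreasing function of distance. This class includes the log-correlated fields. The answer is a pointwise integral test, which compares a local $t$-statistic with its multiple-testing critical value. It determines exactly which monotone drifts can be hidden at a uniformly random time. In particular, it closes the gap $2\le\varepsilon\le\sqrt8$ left by Davis and Monroe (1984).

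## 1 Introduction

Whether a signal can be told apart from white noise is an old question with a complete answer when the position of the signal is known. Consider
$$
X_t=W_t+\int_0^t b(s-U)\,ds, \tag{1}
$$
where $W$ is a Brownian motion and $b$ is integrable but explodes at the origin. If $U$ is a constant, the Cameron–Martin theorem says that the law of $X$ is singular with respect to Wiener measure if and only if $\int b^2=\infty$. If $U$ is random and unobserved, the burst has to compete with the exceptional times of $W$ itself, and it may disappear among them. This raises three questions. Which profiles $b$ can be hidden? How does the answer depend on the law of $U$? And when the burst is visible, which statistic sees it? This paper answers all three for monotone profiles, the last under a growth condition.

Davis and Monroe (1984) studied $W_t+\varepsilon\sqrt{(t-U)^+}$ with $U$ uniform. They proved absolute continuity for $\varepsilon<2$ and singularity for $\varepsilon>\sqrt8$, leaving the values in between undecided. The likelihood ratio in their problem is the total mass of what Kahane (1985) later called a Gaussian multiplicative chaos. Shamov (2016) showed that the correspondence is general: a chaos is non-degenerate exactly when the associated random shift is invisible.

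The general problem is thus to decide, for a covariance $K$ and a reference measure $\nu$, how much of $\nu$ survives in the chaos. For $K=\gamma^2\log(1/|x-y|)+O(1)$, Kahane showed that dimension above $\gamma^2/2$ gives survival and dimension below it gives degeneracy; see also Berestycki (2017). This theory, with the known degeneracy of Lebesgue measure at the critical value, can be used to treat the pure square root above. It does not decide general measures of critical dimension or general covariances near the threshold. Kahane proposed a criterion based on energies for the kernel $e^{K/2}$, which Sato and Tamashiro (1994) disproved. The closest work in spirit is Lacoin (2024). He constructs the renormalized critical chaos, a different object, for singular measures under a condition involving lower envelopes of a Bessel process.

For the Poisson counterpart, random covering, exact criteria are classical (Shepp, 1972; Kahane, 1990). In the Gaussian case we know of no necessary and sufficient condition either for log-correlated fields with a general measure or for Lebesgue measure with a general monotone covariance. Theorem 1 covers both.

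Our criterion can be read in terms of the approach of Christensen, Oomen and Renò (2022) to flash crashes, from which we take the notion of a drift burst. They measure an explosive drift against the local noise with a $t$-statistic, relate its strength to the structural integral $\int(\mu/\sigma)^2$, and handle the unknown time with a maximum statistic. At the borderline explosion rate, their statistic has a shifted normal limit and does not diverge. Adapting their maximum statistic in Section 3.2, we use all bandwidths at once and index them by the structural integral. The noise at the true location then becomes a random walk, and the question is whether this walk crosses the multiplicity correction infinitely often. We prove that this question decides visibility for every test.

The proof transfers the problem to a hierarchical model through the interpolation formula of Kahane (1985). There we apply the spine method of Kahane and Peyrière (1976) and Lyons (1997); see also Biggins and Kyprianou (2004). Randomly shifted grids are borrowed from metric geometry and harmonic analysis (Bartal, 1996; Nazarov, Treil and Volberg, 2003). The transfer is exact because, for any measure, it changes the boundary of the walk by only a logarithm, and a logarithm is a Cameron–Martin shift.

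Section 2 sets up the model. Section 3 states the criterion and its consequences for drift bursts. Section 4 works out examples, and Section 5 concludes. All proofs are in the appendices.

## 2 The model

Let $D\subset\mathbb R^d$ be compact, let $\nu$ be a Borel probability measure on $D$, and let $b_1,b_2,\dots$ be continuous real functions on $D$. Let $\xi=(\xi_i)$ be independent standard normal variables with joint law $P$. Let $U\sim\nu$ be independent of $\xi$, and set $Y_i=\xi_i+b_i(U)$. Write $Q$ for the law of $Y$, and $Q_A$ for the measure $\Pr(Y\in\cdot\,,\,U\in A)$.

On the first $N$ coordinates, $Q_A$ has density
$$
M_N(A)=\int_A\exp\Big(\sum_{i\le N}\big(b_i(x)\xi_i-\tfrac12b_i(x)^2\big)\Big)\nu(dx)
$$
with respect to $P$. This is a nonnegative martingale. Its limit $M(A)$ is the mass given to $A$ by the chaos of the field $\sum_i b_i\xi_i$. By the Lebesgue decomposition, $M(A)$ is also the density of the absolutely continuous part of $Q_A$.

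For a probability measure $m$ on $D$, define the energies
$$
\mathcal E_N(m)=\sum_{i\le N}\Big(\int b_i\,dm\Big)^2,\qquad \mathcal E(m)=\lim_N\mathcal E_N(m)\in[0,\infty].
$$

**Assumption 1.** There are a constant $\Lambda\ge1$ and a nonincreasing function $k:(0,\infty)\to[0,\infty)$, with $k(0):=k(0+)=\infty$ and $k(\infty)=0$, such that for every probability measure $m$ on $D$,
$$
\iint k(\Lambda|x-y|)\,dm\,dm-\Lambda\;\le\;\mathcal E(m)\;\le\;\iint k(|x-y|/\Lambda)\,dm\,dm+\Lambda .
$$

The assumption says that the covariance is $k(|x-y|)$, up to a bounded error and a bounded distortion of distances. No continuity, convexity or scale invariance of $k$ is required.

Kahane's setting, where $K$ is a sum of continuous, nonnegative, positive definite kernels, is included whenever $K=k(|x-y|)+O(1)$. To see this, expand each summand in continuous functions; monotone convergence then gives $\mathcal E(m)=\iint K\,dm\,dm$. The planar Gaussian free field on a compact subset of a bounded domain is included through its eigenfunction expansion. Appendix A verifies the assumption for Eq. (1).

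## 3 Identification

Let $\mathbb B(x,r)$ be the closed ball and $B$ a standard Brownian motion. For integers $j\ge1$ and $x$ in the support of $\nu$, put
$$
r_j=\sup\{r>0:k(r)\ge j\},\qquad g_x(j)=\log\frac1{\nu(\mathbb B(x,r_j))}-\frac j2 .
$$

These quantities have a simple interpretation. Locations within $r_j$ of $x$ share $j$ units of information. A $t$-statistic built on that information equals $(j+B_j)/\sqrt j$ if the signal is at $x$. Since
$$
\Pr(N(0,1)>c)\le e^{j/2-c\sqrt j},
$$
a critical value that charges the ball its own prior mass is
$$
c=\frac{j/2+\log\big(1/\nu(\mathbb B(x,r_j))\big)}{\sqrt j}.
$$
The statistic reaches this value exactly when $B_j\ge g_x(j)$.

Call $g:\mathbb N\to\mathbb R$ an *upper function* if, almost surely, $B_j\ge g(j)$ for only finitely many $j$. Define
$$
\varphi_g(v)=\frac1{\sqrt v}\inf_{j\ge1}\Big[\max(g(j),1)\,\max(1,v/j)\Big],\qquad
I(g)=\int_1^\infty\big(1+\varphi_g(v)\big)e^{-\varphi_g(v)^2/2}\,\frac{dv}v .
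$$
The infimum only removes oscillations. If $g\ge1$ increases and $g(j)/j$ decreases, then $\varphi_g(j)=g(j)/\sqrt j$. Appendix B proves that $g$ is an upper function if and only if $I(g)<\infty$.

**Theorem 1.** *Suppose Assumption 1 holds, and let $R=\{x\in\operatorname{supp}\nu:I(g_x)<\infty\}$. Then, for every Borel set $A\subset D$,*
$$
E\,M(A)=\nu(A\cap R).
$$
*In particular, $Q_R\ll P$ and $Q_{D\setminus R}\perp P$. The laws $Q$ and $P$ are equivalent if and only if $\nu(R)=1$, and singular if and only if $\nu(R)=0$.*

**Proof.** See Appendix A. ∎

The theorem identifies the surviving part of an arbitrary measure, with no undecided boundary case.

### 3.1 A burst at a uniformly distributed time

We return to Eq. (1). Let $b$ vanish outside $(0,1]$ and be nonnegative, nonincreasing and integrable on $(0,1]$, with $\int b^2=\infty$. Introduce the structural integral and its inverse,
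$$
V(r)=\int_r^1b(t)^2dt,\qquad \rho_j=\sup\{r:V(r)\ge j\},
$$
and set $G(j)=\log(1/\rho_j)-j/2$.

**Theorem 2.** *Let $U$ be uniform on $(0,1)$ and independent of $W$, and let $X$ be observed on $[0,\tau]$, where $\tau\ge1$.*

*(i) If $I(G)<\infty$, the law of $X$ is equivalent to Wiener measure.*

*(ii) If $I(G)=\infty$, it is singular with respect to Wiener measure. Moreover, $U$ is a stopping time of the completed, right-continuous filtration of $X$.*

**Proof.** See Appendix A. ∎

A burst is therefore either equivalent to noise or recognized the instant it starts.

In case (i), $X$ has an equivalent martingale measure in its own filtration, although its volatility is constant and its drift violates the structural condition on every path. This does not conflict with Christensen, Oomen and Renò (2022), whose filtration contains the drift. It shows that the resulting arbitrage can be closed to anyone who sees only the price. In case (ii), Lévy's characterization rules out such a measure.

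For a general law of $U$, Theorem 1 applies with $k(r)=\int b(t)b(t+r)\,dt$.

### 3.2 Optimality of the maximum statistic

Let $\beta_j=b\,1_{(\rho_j,1]}$, so that $\int\beta_j^2=j$. With $X$ observed on $[0,2]$, define
$$
T_j(u)=\frac1{\sqrt j}\int\beta_j(t-u)\,dX_t,\qquad
T_j^*=\max_{u\in[0,1]\cap\rho_jj^{-2}\mathbb Z}T_j(u),\qquad
c_j=\frac{j/2+\log(j^4/\rho_j)}{\sqrt j}.
$$

**Theorem 3.** *Suppose $\sup_t t\,b(t)^2<\infty$. If $X=W$, then almost surely $T_j^*>c_j$ for only finitely many $j$. If $X$ follows Eq. (1) with any fixed $U\in[0,1]$, and $I(G)=\infty$, then almost surely $T_j^*>c_j$ for infinitely many $j$.*

**Proof.** See Appendix A. ∎

By Theorem 2(i), whenever this test does not separate the two laws, no test does.

## 4 The criterion at work

**The square root.** For the signal $\varepsilon\sqrt{(t-U)^+}$, we have $b(t)=\varepsilon/(2\sqrt t)$ and $G(j)=(4/\varepsilon^2-1/2)j$. The law is equivalent to Wiener measure if $\varepsilon<\sqrt8$ and singular if $\varepsilon\ge\sqrt8$.

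**A flash crash.** Let $b(t)=a_1|t|^{-1/2}$ for $t<0$ and $b(t)=a_2t^{-1/2}$ for $t>0$, with arbitrary signs. The cross term in the energy is at most $2\pi|a_1a_2|$ in absolute value. As in the proof of Theorem 2, Assumption 1 holds on $[\delta,1-\delta]$ with $k(r)=(a_1^2+a_2^2)\log_+(1/r)$. For uniform $U$, the law on $[0,1]$ is equivalent to Wiener measure if $a_1^2+a_2^2<2$, and singular otherwise.

**Inside the critical window.** Write $\ell=\log(1/r)$, fix $c>0$, and let
$$
\psi(\ell)=2\ell-c\sqrt{\ell\log\log\ell}.
$$
Take $b(t)^2=\psi'(\log(1/t))/t$ near zero and $b=0$ elsewhere. Then $V(r)=\psi(\ell)+O(1)$ and
$$
G(j)^2/j=(c^2/8)\log\log j+o(1).
$$
For $c>4$, $G$ is an upper function by the law of the iterated logarithm. For $c\le4$, $I(G)=\infty$ by comparison with $\int dv/(v\log v)$. The burst is invisible if and only if $c>4$.

Here $k=V+O(1)$, by Eq. (4) below with $\theta=r$, so $\int_0^1e^{k(r)/2}dr<\infty$ for every $c>0$. Finite energy for $e^{K/2}$ is therefore insufficient even for Lebesgue measure on an interval.

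**Log-correlated fields at the critical dimension.** Let $k(r)=\gamma^2\log_+(1/r)$, so that $r_j=e^{-j/\gamma^2}$. A lower local dimension above $\gamma^2/2$ makes $g_x$ grow at least linearly, and one below it makes $g_x$ negative infinitely often. This recovers Kahane's theorem. At equality, the test continues to decide. For instance, suppose that $\nu$-almost everywhere
$$
\nu(\mathbb B(x,r))\asymp r^{\gamma^2/2}\exp\big(-c\sqrt{\ell\log\log\ell}\big).
$$
Then $g_x(j)^2/j=(c/\gamma)^2\log\log j+o(1)$. The chaos is non-degenerate if $c>\sqrt2\,\gamma$ and vanishes if $0\le c\le\sqrt2\,\gamma$.

## 5 Conclusion

For covariances that decrease with distance, a Gaussian multiplicative chaos retains exactly those points at which a local $t$-statistic eventually stays below its multiplicity-corrected critical value. This gives a necessary and sufficient condition for every reference measure, and a complete description of the monotone drifts that can be hidden at a random time.

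The argument uses finite dimension and approximate monotonicity. It does not settle Kahane's problem for arbitrary covariances, nor does it say when a degenerate chaos has a nontrivial renormalization.

## A Mathematical appendix

Throughout, $C$ denotes a finite constant whose value may vary. We use Lemma 4 of Appendix B, which is independent of this appendix.

The first lemma is Kahane's inequality. The point to note is that its proof needs only an ordering of energies.

**Lemma 1.** *Let $F\subset D$ be compact. Let $H,H'$ be fields on $F$, each a finite sum of continuous functions with independent standard normal coefficients. Denote their covariances by $K,K'$, and put*
$$
Z=\int_Fe^{H(x)-K(x,x)/2}\,d\nu,\qquad Z'=\int_Fe^{H'(x)-K'(x,x)/2}\,d\nu .
$$
*Suppose that, for some $c\ge0$,*
$$
\iint K\,dm\,dm\le\iint K'\,dm\,dm+c
$$
*for every probability measure $m$ on $F$. Then $Ef(Z)\le Ef(\Xi Z')$ for every convex Lipschitz $f$ on $[0,\infty)$. Here $\Xi=e^{\sqrt c\,\zeta-c/2}$, with $\zeta$ an independent standard normal variable.*

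**Proof.** Adding $\sqrt c\,\zeta$ to $H'$ reduces the claim to $c=0$. By approximation, assume $f$ is smooth with bounded first two derivatives. Take $H,H'$ independent, and let $\mu_t$ be the random measure obtained by the same exponential formula from $\sqrt{1-t}\,H+\sqrt t\,H'$. Gaussian integration by parts gives
$$
\frac d{dt}Ef(\mu_t(F))=\frac12E\Big[f''(\mu_t(F))\iint(K'-K)\,d\mu_t\,d\mu_t\Big].
$$
This is nonnegative because $\mu_t$ is a positive measure. ∎

We combine Lemma 1 with the following form of Dini's argument:

**(D)** If continuous functions $f_L$ on a compact space increase to a limit that is at least a continuous function $f$, then $f_L>f-1$ everywhere for large $L$.

Indeed, the open sets $\{f_L>f-1\}$ increase and cover the space. We apply (D) on the weakly compact space of probability measures on $F$.

**Lemma 2.** *Partition $\mathbb R^d$ into a grid of half-open cubes of side $s$, and let $\square(x)$ be the cube containing $x$. For every Borel $A\subset D$ and $r\ge s$,*
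$$
\int_A\frac{\nu(\mathbb B(x,r))}{\nu(A\cap\square(x))}\,\nu(dx)\le(5r/s)^d .
$$

**Proof.** A cube with $\nu(A\cap\square)>0$ contributes at most the mass of its closed $r$-neighborhood. Each point lies in at most $(2r/s+3)^d$ such neighborhoods. ∎

Next we define the hierarchical model. Let $F\subset D$ be compact with $\nu(F)>0$. Take a sequence of finite partitions of $F$ into compact cells, each refining the previous one. Let $C_j(x)$ be the cell of level $j$ containing $x$, with $C_0(x)=F$. Attach an independent standard normal variable $\eta_{j,C}$ to each cell at each level $j\ge1$, and put
$$
S_L(x)=\sum_{j\le L}\eta_{j,C_j(x)},\qquad Z_L=\int_Fe^{S_L(x)-L/2}\,\nu(dx).
$$
The covariance of $S_L$ is
$$
K_L(x,y)=\#\{1\le j\le L:C_j(x)=C_j(y)\}.
$$
It is continuous on $F\times F$, since the cells are relatively open.

Compactness of the cells can always be arranged. Suppose we are given nested finite Borel partitions of $D$, a Borel set $A$, and $\epsilon>0$. For each $j$, shrink the traces of the level-$j$ cells on $A$ to compact sets, with total loss of mass less than $\epsilon2^{-j}$. Intersecting over $j$ gives a compact $F\subset A$ with $\nu(A\setminus F)<\epsilon$ that meets every cell in a compact set.

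**Lemma 3.** *(i) Suppose that, for some $p$ and almost every $x\in F$, we have $x\in R$ and $\nu(C_j(x))\le j^p\,\nu(\mathbb B(x,r_j))$ for all large $j$. Then $(Z_L)$ is uniformly integrable.*

*(ii) Suppose that, for almost every $x\in F$, we have $x\notin R$ and $\nu(C_j(x))\ge j^{-2}\nu(\mathbb B(x,r_j))$ for all large $j$. Then $Z_L\to0$ almost surely.*

**Proof.** Draw $U$ from $\nu(\cdot\mid F)$ and add one to each variable $\eta_{j,C_j(U)}$. Call the resulting law $\widehat P$. On the first $L$ levels, the law of $\eta$ has density $Z_L/\nu(F)$ with respect to its original law. Under $\widehat P$ we have $S_j(U)=j+B_j$, where $(B_j)$ is a standard Gaussian random walk independent of $U$.

(i) Split the integral defining $Z_L$ according to the last level at which $x$ shares a cell with $U$. The variables beyond that level are unaffected by the shift. Hence
$$
\widehat E[Z_L\mid U,B]\le\Sigma:=\sum_{j\ge0}\nu(C_j(U))\,e^{B_j+j/2}.
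$$
For large $j$, the $j$th term is at most $j^pe^{B_j-g_U(j)}$. By Lemma 4, almost surely $B_j<g_U(j)-(p+2)\log j$ eventually. So $\Sigma<\infty$ almost surely, and
$$
\sup_LE[Z_L;Z_L>t]=\nu(F)\sup_L\widehat P(Z_L>t)\le\widehat E\min(1,\Sigma/t)\longrightarrow0
$$
as $t\to\infty$.

(ii) Keeping only the cell that contains $U$ gives, for large $j$,
$$
Z_j\ge\nu(C_j(U))\,e^{B_j+j/2}\ge j^{-2}e^{B_j-g_U(j)}.
$$
By Lemma 4, almost surely $B_j\ge g_U(j)+3\log j$ infinitely often. Thus $\limsup Z_j=\infty$ under $\widehat P$, whereas $Z_j$ has a finite limit under the original law. The two laws of $\eta$ are singular, so that limit is zero. ∎

**Proof of Theorem 1.** The set $R$ is Borel, because $x\mapsto\nu(\mathbb B(x,r_j))$ is Borel for each $j$. The set functions $EM(A)$ and $\nu(A)-EM(A)$ are additive and nonnegative. It therefore suffices to find:

- compact subsets $F$ of $R$, of mass arbitrarily close to $\nu(R)$, with $EM(F)=\nu(F)$;
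- compact subsets $F$ of $D\setminus R$, of mass arbitrarily close to $\nu(D\setminus R)$, with $EM(F)=0$.

*Step 1: survival on $R$.* Assume $\nu(R)>0$ and fix a large $\kappa$. For each $j$, take a grid of side $\kappa j^2r_j$ with a uniformly random shift. Call $x$ *padded* if, for every $j$, the ball $\mathbb B(x,\Lambda r_j)$ lies in one cube of the $j$th grid. A given $x$ fails to be padded with probability at most
$$
\sum_j\frac{2d\Lambda}{\kappa j^2}\le\frac{4d\Lambda}\kappa .
$$
By Fubini's theorem, we can fix the shifts so that the points that are not padded have mass at most $4d\Lambda/\kappa$.

Let the partition of level $j$ be the common refinement of the first $j$ grids. Choose a compact set $F$ of padded points of $R$, with compact cells, such that $\nu(R\setminus F)\le5d\Lambda/\kappa$.

We have $C_j(x)\subset\mathbb B(x,\sqrt d\,\kappa j^2r_j)$. Lemma 2, with $A=D$ and cubes of side $r_j/\sqrt d$, gives
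$$
\int\frac{\nu(\mathbb B(x,\sqrt d\,\kappa j^2r_j))}{\nu(\mathbb B(x,r_j))}\,\nu(dx)\le Cj^{2d}.
$$
By Markov's inequality and the Borel–Cantelli lemma, the integrand is at most $j^{2d+2}$ for all large $j$, almost everywhere. Lemma 3(i) shows that $(Z_L)$ is uniformly integrable.

Let $x,y\in F$ and suppose $k(|x-y|/\Lambda)\ge j$. Then $|x-y|\le\Lambda r_j\le\Lambda r_i$ for all $i\le j$. As $x$ is padded, $C_j(x)=C_j(y)$. It follows that
$$
\lim_LK_L(x,y)\ge k(|x-y|/\Lambda)-1 .
$$
By Assumption 1 and monotone convergence,
$$
\mathcal E_N(m)\le\lim_L\iint K_L\,dm\,dm+\Lambda+1 .
$$
By (D), for each $N$ there is an $L$ such that
$$
\mathcal E_N(m)\le\iint K_L\,dm\,dm+\Lambda+2
$$
for all probability measures $m$ on $F$. Lemma 1 with $c=\Lambda+2$ yields
$$
\sup_NE(M_N(F)-t)^+\le\sup_LE(\Xi Z_L-t)^+ .
$$
The right side vanishes as $t\to\infty$, because $\Xi$ is integrable and independent of the uniformly integrable family $(Z_L)$. Hence $(M_N(F))$ is uniformly integrable and $EM(F)=\nu(F)$. Letting $\kappa\to\infty$ completes this step.

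*Step 2: degeneracy off $R$.* Assume $\nu(D\setminus R)>0$. Let $s_j$ be the largest integer power of two with $\Lambda\sqrt d\,s_j<r_j$. The dyadic grids of side $s_j$ are nested. Choose a compact $F\subset D\setminus R$ of nearly full mass that meets all their cubes in compact sets, and use these traces as cells.

Since $r_j/s_j\le2\Lambda\sqrt d$, Lemma 2 with $A=F$ gives
$$
\int_F\frac{\nu(\mathbb B(x,r_j))}{\nu(C_j(x))}\,\nu(dx)\le C .
$$
The integrand is thus at most $j^2$ for all large $j$, almost everywhere. By Lemma 3(ii), $Z_L\to0$.

If $C_j(x)=C_j(y)$, then $\Lambda|x-y|<r_j$, and so $k(\Lambda|x-y|)\ge j$. Hence $K_L(x,y)\le k(\Lambda|x-y|)$. By Assumption 1 and (D), for each $L$ and all sufficiently large $N$,
$$
\iint K_L\,dm\,dm\le\mathcal E_N(m)+\Lambda+1
$$
for all probability measures $m$ on $F$. Lemma 1 with $f(z)=e^{-z}$ gives $Ee^{-Z_L}\le Ee^{-\Xi M_N(F)}$. Let $N\to\infty$ and then $L\to\infty$. We obtain $Ee^{-\Xi M(F)}=1$, that is, $M(F)=0$ almost surely.

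*Step 3: equivalence.* We have proved $EM(A)=\nu(A\cap R)$. The claims about absolute continuity and singularity follow from the Lebesgue decomposition. Since each $b_i$ is bounded, changing finitely many $\xi_i$ multiplies $M_N(D)$ by a factor bounded away from zero and infinity, uniformly in $N$. Thus $\{M(D)>0\}$ is a tail event. If $\nu(R)=1$, it has probability one, and $Q$ is equivalent to $P$. ∎

**Proof of Theorem 2.** *Step 1: reduction to Theorem 1.* Fix $0<\delta<q$. Observe $X$ on $[0,q]$ and condition on $U\in D=[0,\min(1,q-\delta)]$. Let $(e_i)$ be the orthonormal cosine basis of $L^2[0,q]$. The pathwise integrals $\int e_i\,dX$ determine $X$. They equal $\xi_i+b_i(U)$, where
$$
\xi_i=\int_0^qe_i\,dW,\qquad b_i(u)=\int_0^qe_i(t)\,b(t-u)\,dt .
$$
The functions $b_i$ are continuous, because translation is continuous in $L^1$.

An integrable function belongs to $L^2$ exactly when its cosine coefficients are square summable. Parseval's identity and Tonelli's theorem therefore give, in $[0,\infty]$,
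$$
\mathcal E(m)=\iint\Big(\int_0^qb(t-u)\,b(t-u')\,dt\Big)m(du)\,m(du'). \tag{2}
$$
Put $k(r)=\int b(t)b(t+r)\,dt$. This function is nonincreasing, finite for $r>0$, and zero for $r\ge1$. Monotonicity of $b$ gives, for $r,\theta\in(0,1]$,
$$
k(r)\ge V(r), \tag{3}
$$
$$
k(r)\le V(\theta)+b(r)\int_0^\theta b(t)\,dt . \tag{4}
$$
In particular, $k(0+)=\infty$. The inner integral in Eq. (2) lies between $k(|u-u'|)-\int_\delta^\infty b^2$ and $k(|u-u'|)$. So Assumption 1 holds.

At interior points $x$ of $D$, the function $g_x(j)$ differs by a constant, for large $j$, from
$$
g(j)=\log(1/r_j)-j/2 .
$$
By Theorem 1 and Lemma 4, the conditional law of $X$ is equivalent to Wiener measure if $g$ is an upper function, and singular otherwise. Letting $\delta\downarrow0$ along a sequence gives the same statement conditionally on $U<q$.

*Step 2: $g$ is an upper function if and only if $G$ is.* By Eq. (3), $g\le G$, which proves one direction.

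Suppose $G$ is an upper function. Then $G(j)\ge0$ eventually, so $V(r)\le2\log(1/r)+C$. Since $t\,b(t)^2/2\le V(t/2)$, we get
$$
b(t)\le C\sqrt{\log(2/t)/t}.
$$
Put $\ell_j=\log(1/\rho_j)$, and apply Eq. (4) with $\theta=\rho_j$ and $r=\rho_j\ell_j^2$. For large $j$ this gives
$$
k(\rho_j\ell_j^2)\le j+C\sqrt{\ell_j/(\rho_j\ell_j^2)}\,\sqrt{\rho_j\ell_j}=j+C .
$$
Hence there is an integer $a$ with $r_{j+a}\le\rho_j\ell_j^2$ for all large $j$. The map $\ell\mapsto\ell-2\log\ell$ increases for $\ell\ge2$, and $\ell_j=G(j)+j/2$. Replacing $\ell_j$ by $\min(\ell_j,3j/2)$, we find
$$
g(j+a)\ge\ell_j-2\log\ell_j-\tfrac{j+a}2\ge\min(G(j),j)-3\log j
$$
for large $j$. The minimum of two upper functions is an upper function, and almost surely $|B_{j+a}-B_j|\le\log j$ eventually. Lemma 4 now shows that $g$ is an upper function.

*Step 3: conclusion.* Taking $q=\tau$ proves the dichotomy. Suppose $I(G)=\infty$, and let $0<q\le1$. Given $U<q$, the path on $[0,q]$ has a law singular to Wiener measure. Given $U\ge q$, its law is Wiener measure. Therefore $\{U<q\}$ agrees almost surely with an event in $\sigma(X_s:s\le q)$. This proves that $U$ is a stopping time. ∎

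**Proof of Theorem 3.** If $X=W$, each $T_j(u)$ is standard normal. It exceeds $c_j$ with probability at most $e^{j/2-c_j\sqrt j}=\rho_jj^{-4}$. The grid has at most $2j^2/\rho_j$ points, so the Borel–Cantelli lemma proves the first claim.

Under Eq. (1), let $u_j$ be the largest grid point not exceeding $U$. On the support of $\beta_j(\cdot-u_j)$ we have $0<t-U\le t-u_j$. Therefore
$$
\int\beta_j(t-u_j)\,b(t-U)\,dt\ge j .
$$
The variables $B_j=\int\beta_j(t-U)\,dW_t$ form a standard Gaussian random walk. The function $\beta_j$ is bounded by $b(\rho_j)$ and has total variation at most $2b(\rho_j)$. Consequently
$$
\int\big(\beta_j(t-u_j)-\beta_j(t-U)\big)^2dt\le2b(\rho_j)^2\rho_jj^{-2}\le Cj^{-2}.
$$
These variances are summable, so almost surely $\sqrt j\,T_j^*\ge j+B_j-o(1)$.

If $I(G)=\infty$, Lemma 4 gives $B_j\ge G(j)+5\log j$ infinitely often. For all large such $j$,
$$
\sqrt j\,T_j^*\ge j/2+\log(j^5/\rho_j)-o(1)>\sqrt j\,c_j .
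$$
This proves the second claim. ∎

## B The integral test

For monotone boundaries, part (iii) below is the classical test of Kolmogorov and Erdős (Erdős, 1942). The functions $g_x$ may oscillate, so we prove the version we need.

**Lemma 4.** *Let $g:\mathbb N\to\mathbb R$.*

*(i) If $g$ is not an upper function, then almost surely $B_j\ge g(j)$ infinitely often.*

*(ii) For every real $a$, the function $g(j)+a\log j$ is an upper function if and only if $g$ is. The same holds for any perturbation of order $O(\log j)$.*

*(iii) The function $g$ is an upper function if and only if $I(g)<\infty$.*

**Proof.** Part (i) is the Hewitt–Savage law. The increments of $a\log j$ are square summable, so $(B_j-a\log j)$ and $(B_j)$ have equivalent laws. This and monotonicity in $g$ prove (ii).

For (iii), write $\varphi=\varphi_g$ and $h(v)=\sqrt v\,\varphi(v)$. The function $h$ is nondecreasing and $h(v)/v$ is nonincreasing. Hence
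$$
\sqrt{v/w}\le\varphi(w)/\varphi(v)\le\sqrt{w/v}\qquad(v\le w). \tag{5}
$$
Let $\overline\Phi$ be the standard normal tail. Recall that $\overline\Phi(a)\asymp(1+a)^{-1}e^{-a^2/2}$ for $a\ge0$.

*Convergence.* Suppose $I(g)<\infty$. Then $h$ is unbounded, so $g(j)\ge h(j)$ for large $j$. Set $t_0=1$ and
$$
t_{n+1}=t_n\big(1+(1+\varphi(t_n))^{-2}\big).
$$
Then $t_n\to\infty$. By Eq. (5), $\varphi^2$ stays within one of $\varphi(t_n)^2$ on $[t_n,t_{n+1}]$. This interval therefore contributes at least a constant multiple of $\overline\Phi(\varphi(t_n))$ to $I(g)$. By reflection,
$$
\Pr\Big(\max_{v\le t_{n+1}}B_v\ge h(t_n)\Big)=2\overline\Phi\Big(\varphi(t_n)\sqrt{t_n/t_{n+1}}\Big)\le C\,\overline\Phi(\varphi(t_n)).
$$
The Borel–Cantelli lemma shows that $g$ is an upper function.

*Divergence, first part.* Suppose $I(g)=\infty$. Put $O_s=e^{-s/2}B_{e^s}$, $a_s=\varphi(e^s)$, and
$$
N_T=\int_0^T(1+a_s)^2\,1\{O_s>a_s\}\,ds .
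$$
Then $EN_T\to\infty$. Consider times $s,s'$, labeled so that $a:=a_s\le a':=a_{s'}$. Let $\varrho=e^{-|s-s'|/2}$ be the correlation of $O_s$ and $O_{s'}$, and let $p=\Pr(O_s>a,\,O_{s'}>a')$.

Suppose first that $\varrho(1+a')^2\le1/2$. The derivative of this orthant probability with respect to the correlation is the bivariate normal density at $(a,a')$. For correlations in $[0,\varrho]$, that density is at most $Ce^{-(a^2+a'^2)/2}$. Hence
$$
p\le\overline\Phi(a)\overline\Phi(a')+C\varrho\,e^{-(a^2+a'^2)/2}\le C\,\overline\Phi(a)\overline\Phi(a').
$$

Otherwise, use $p\le\overline\Phi(z)$ with $z=(a+a')/\sqrt{2+2\varrho}$. From $(a+a')^2\ge3a^2+a'^2$ we get $z^2-a^2\ge(1-\varrho)a'^2/4$. Thus
$$
p\le\overline\Phi(a)\,e^{-(1-\varrho)a'^2/8}.
$$
For fixed $s$, the integral of $(1+a')^2e^{-(1-\varrho)a'^2/8}$ over the times $s'$ in this second case is bounded by a constant:

- If $|s-s'|\le1$, then $a\le a'\le\sqrt e\,a$ by Eq. (5), and $1-\varrho\ge|s-s'|/3$. The integrand is at most $C(1+a)^2e^{-|s-s'|a^2/24}$.
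- If $|s-s'|>1$, the integrand is at most $C(1+a')^{-2}\le C\varrho$.

Combining the two cases gives $EN_T^2\le C(EN_T)^2+C\,EN_T$. By the Paley–Zygmund inequality, $N_\infty=\infty$ with positive probability. In particular,
$$
\Pr\big(B_v>h(v)\text{ for arbitrarily large }v\big)>0. \tag{6}
$$

*Divergence, second part.* For any countable family of pairs $(t_j,y_j)$,
$$
\Pr\Big(\exists j:\max_{t\le t_j}B_t\ge y_j\Big)\le2\Pr\big(\exists j:B_{t_j}\ge y_j\big). \tag{7}
$$
For a finite family, stop at the first time $t$ at which $B_t\ge y_j$ for some $j$ with $t_j\ge t$. The remaining increment up to that $t_j$ is nonnegative with conditional probability at least $1/2$. The countable case follows by taking limits.

Suppose now that $g$ is an upper function. Then so is $\bar g=\max(g,1)$. Fix $J$. If $B_v>h(v)$, then $B_v>\bar g(j)\max(1,v/j)$ for some $j$. Since $B_v/v\to0$, we must have $j\ge J$ once $v$ is large.

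If $v\le j$, then $\max_{t\le j}B_t\ge\bar g(j)$. If $v>j$, the Brownian motion $\widetilde B_t=tB_{1/t}$ satisfies $\max_{t\le1/j}\widetilde B_t\ge\bar g(j)/j$. Applying Eq. (7) to $B$ and to $\widetilde B$ bounds the probability in Eq. (6) by
$$
4\Pr\big(\exists j\ge J:B_j\ge\bar g(j)\big).
$$
This tends to zero as $J\to\infty$, a contradiction. ∎
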